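\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Fourth order Allen-Cahn equation]{De Giorgi's conjecture for the fourth order
Allen-Cahn equation up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J30, 35B08, 35B35}
\keywords{Extended Fisher-Kolmogorov equation, De Giorgi conjecture, stable solutions}

\begin{abstract}
Bonheure and Hamel conjectured that, for $\beta\ge\sqrt8$ and $N\le8$, a bounded solution
of $\Delta^2u-\beta\Delta u=u-u^3$ in $\R^N$ which increases in one direction is
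one-dimensional. We prove this for $N\le4$, and for $5\le N\le8$ under Savin's limit
condition. We also show that bounded stable solutions in $\R^3$ are one-dimensional, with
no assumption on their energy. The proofs rest on a factorization into two positive
resolvents, which turns stability into a geometric inequality of order zero.
\end{abstract}
\maketitle

\section{Introduction}
The extended Fisher-Kolmogorov equation goes back to Dee and van Saarloos \cite{DS}, who
used it to model fronts in bistable media. After rescaling, its steady states solve the
fourth order Allen-Cahn equation
\begin{align}\label{eq}
\Delta^2u-\beta\Delta u=u-u^3\qquad\text{in }\R^N.
\end{align}
Throughout, $\beta\ge\sqrt8$, and \emph{solution} means bounded entire solution. Solutions
are real analytic, with bounded derivatives of every order. The associated energy is
\begin{align*}
J(u,\Omega)=\int_\Omega\Bigl(\frac12|D^2u|^2+\frac\beta2|\nabla u|^2
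+\frac14(1-u^2)^2\Bigr)dx.
\end{align*}
For $N=1$ there is exactly one increasing solution $U$ with $U(\pm\infty)=\pm1$ and
$U(0)=0$ (see \cite{vdB,PT} and \cite[Section 2]{BH}). By uniqueness it is odd. No such
solution exists for $0\le\beta<\sqrt8$. We call $U(e\cdot x+s)$, with $|e|=1$ and
$s\in\R$, a \emph{layer}.

Bonheure and Hamel \cite[Conjecture 1.2]{BH} conjectured that for $N\le8$ the level sets
of a solution with $\partial_Nu>0$ are hyperplanes. For $-\Delta u=u-u^3$ this is De
Giorgi's conjecture. That case was proved by Ghoussoub and Gui \cite{GG} for $N=2$, by
Ambrosio and Cabr\'e \cite{AC} for $N=3$, and by Savin \cite{Sa} for $N\le8$ under the
condition
\begin{align}\label{lim}
\lim_{x_N\to\pm\infty}u(\hat x,x_N)=\pm1\qquad\text{for each }\hat x\in\R^{N-1}.
\end{align}
It fails for $N\ge9$ \cite{dPKW}. Two recent preprints \cite{CFFFS,LLW} classify the
stable solutions in $\R^3$ and thereby settle $N=4$, and a proof up to $N=8$ is announced
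in \cite{OAI}. These works concern the second order equation. For \eqref{eq}, Bonheure and
Hamel obtained one-dimensional symmetry when the limits \eqref{lim} are \emph{uniform} in
$\hat x$ and $\|u\|_\infty<\sqrt5$. We know of no proof of their conjecture in the
literature for any $N\ge2$. Our main result is the following.

\begin{thm}[The conjecture for $N\le4$]\label{T1}
Let $\beta\ge\sqrt8$ and $N\le4$. Every solution of \eqref{eq} with $\partial_Nu>0$ is a
layer.
\end{thm}

The main step concerns a larger class of solutions.

\begin{defn}
A solution $u$ is stable if
$\int(|\Delta\varphi|^2+\beta|\nabla\varphi|^2+(3u^2-1)\varphi^2)\,dx\ge0$ for all
$\varphi\in C_c^\infty(\R^N)$.
\end{defn}

\begin{thm}[Stable solutions]\label{T2}
Let $\beta\ge\sqrt8$ and $N\le3$. Every stable solution of \eqref{eq} is $1$, $-1$ or a
layer.
\end{thm}

\begin{thm}\label{T3}
Let $\beta\ge\sqrt8$ and $N\le8$, and let $u$ solve \eqref{eq} with $\partial_Nu>0$.
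Suppose that each of the two limits $u^\pm=\lim_{x_N\to\pm\infty}u$ is $1$, $-1$ or a
layer, as is the case under \eqref{lim}. Then $u$ is a layer.
\end{thm}

\begin{rem}
For $5\le N\le8$ we do not remove the hypothesis on $u^\pm$. That part of the conjecture
remains open.
\end{rem}

The starting point is an idea of D. Li \cite{Li}. To bound a stabilized Cahn-Hilliard
scheme in $L^\infty$, he factors its fourth order operator into two second order operators
with positive inverses. He then shifts the linear part of the cubic so that it has an
invariant interval. For \eqref{eq}, we add $2u$ to both sides. The condition
$\beta\ge\sqrt8$ says exactly that there are $0<k\le k_1$ with $k^2+k_1^2=\beta$ and
$k^2k_1^2=2$. Thus
\begin{align}\label{conv}
u=K*g(u),\qquad g(s)=\tfrac12(3s-s^3),
\end{align}
where $K>0$ is the kernel of $2(k^2-\Delta)^{-1}(k_1^2-\Delta)^{-1}$. Such factorizations
also appear in \cite{vdB,BH}, where they yield comparison principles.

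Here we use \eqref{conv} in the second variation as well. The resulting inequality
\eqref{SZ} contains no derivative of the test function, and two oppositely oriented layers
enter it with a favorable sign. Moreover $g'(\pm1)=0$, so the tails of a layer are
negligible compared with the interaction between layers. We can therefore test stability
on one sheet of the interface at a time. No analogue of the curvature and separation
estimates of Wang and Wei \cite{WW} is needed.

\begin{rem}
Several other ideas are borrowed. Inequality \eqref{SZ} is a nonlocal form of that of
Sternberg and Zumbrun \cite{SZ}; compare \cite{HRSV,CSV}. The plan of isolating a cluster
of non-flat points and cutting off along the surrounding layers is modelled on the second
order theory \cite{CFFS,CFFFS,LLW}. The area estimate is Pogorelov's argument \cite{Po}.
Theorem \ref{T3} is proved by excess decay, as in Wang's proof \cite{Wa} of Savin's
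theorem, with stability used in the manner of Schoen and Simon \cite{SS}.
\end{rem}

Section 2 draws the consequences of \eqref{conv} and reduces Theorem \ref{T1} to Theorems
\ref{T2} and \ref{T3}. These are proved in Sections 3 and 4.

\section{Proof of Theorem \ref{T1}, and resolvent bounds}
The kernel $K$ is twice the convolution of two Yukawa potentials. Hence it is radial, has
a positive lower bound on each bounded set, and satisfies
\begin{align}\label{K}
\int K=1,\qquad C_0:=\int Ke^{3k|x|/4}dx<\infty,\qquad 1_{B_2}*K\le CK.
\end{align}
By Lemma \ref{Lbound} below, $|u|<1$ unless $u\equiv\pm1$. From now on we assume $|u|<1$,
so that $g'(u)=\frac32(1-u^2)>0$. Put $Z=\nabla(g(u))$. Then
\begin{align}\label{jac}
\nabla u=K*Z,\qquad Z=g'(u)\nabla u.
\end{align}
In particular $U'>0$. Regard $K$ as an operator on $L^2$. Stability means that
$g'(u)^{1/2}K^{1/2}$ has norm at most $1$. Passing to the adjoint, this is equivalent to
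\begin{align}\label{dual}
\int\psi\,K*\psi\le\int\frac{\psi^2}{g'(u)}\qquad\text{whenever the right side is finite.}
\end{align}

\subsection*{Proof of Theorem \ref{T1}}
If $\partial_Nu>0$, then by \eqref{jac} the operator $g'(u)^{1/2}Kg'(u)^{1/2}$ fixes the
positive function $g'(u)^{1/2}\partial_Nu$. By the Schur test, $u$ is stable. Stability
passes to locally uniform limits. It is also unaffected by adding or deleting a variable
on which the solution does not depend (use the Fourier transform, respectively a long
cutoff, in that variable). So $u^\pm$ are stable solutions in $\R^{N-1}$. For $N\le4$,
Theorem \ref{T2} shows that the hypothesis of Theorem \ref{T3} holds. \qed

\begin{lem}\label{Lbound}
In any dimension, a solution satisfies $|u|<1$ or $u\equiv\pm1$.
\end{lem}
In \cite{BH} the bound $|u|\le1$ is proved assuming $\|u\|_\infty^2<1+\beta^2/2$. We
dispense with that assumption by using a convex auxiliary function, in the spirit of
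\cite{DM}.
\begin{proof}
Let $\mu=\beta/2$, $w=\mu u-\Delta u$ and $P=\frac14u^4+\frac12(\mu^2-1)u^2+\frac12w^2$.
Since $\Delta w=\mu w-(1+\mu^2)u+u^3$ and $P$ is convex in $(u,w)$,
\begin{align*}
\Delta P\ge\mu\bigl((w-\mu u)^2+u^4-u^2\bigr).
\end{align*}
For some limit of translates of $u$, the function $P$ attains its maximum, with value the
original $\sup P$. At that point $|u|\le1$ and
$|w|\le\mu|u|+\sqrt{1-u^2}\le\sqrt{\mu^2+1}$. Hence $\sup P\le\frac14+\mu^2$, which forces
$u^2<3$ everywhere. Now $|g|\le1$ on $[-2,2]$; this is the cubic inequality
\cite[Lemma 2.2]{Li}. The claim follows from \eqref{conv}, since $K>0$ and $\int K=1$.
\end{proof}

Let $\delta_0=1/(6C_0)$ and $T=\{|u|\le1-\delta_0\}$. The measure
$\mathcal S=\sum_{j\ge0}(3\delta_0)^jK^{*j}$ satisfies
$\int e^{3k|x|/4}d\mathcal S\le2$. By iteration, for bounded $w$ and $f$,
\begin{align}\label{neu}
w\le f+3\delta_0K*w\quad\Longrightarrow\quad w\le\mathcal S*f.
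\end{align}

\begin{lem}\label{Ldecay}
We have $|D^ju|\le C_j(1-u^2)$ for $j\ge1$, and $1-u^2\le Ce^{-\frac34k\dist(x,T)}$. In
particular $T\ne\emptyset$ and $|Z|\le Ce^{-\frac32k\dist(x,T)}$.
\end{lem}
\begin{proof}
The function $w=1-u=K*(1-g(u))$ solves $\Delta^2w-\beta\Delta w+u(1+u)w=0$. Interior
estimates and \eqref{K} give $|D^jw|\le C_j1_{B_2}*w\le C_jw$. The same holds for $1+u$.
If a ball $B$ centered at $x$ misses $T$, we may suppose $u>0$ in $B$. There
$1-g(u)=\frac12w^2(2+u)\le3\delta_0w$. Thus $w\le2K*1_{B^c}+3\delta_0K*w$, and
\eqref{neu} applies.
\end{proof}

Let $n=Z/|Z|$, taken to be any unit vector where $Z=0$. In double integrals a tilde
denotes evaluation at $y$, and other functions are evaluated at $x$. Define
\begin{gather*}
dm=K(x-y)|Z||\tilde Z|\,dxdy,\qquad
\B(x)=|Z(x)|\int K(x-y)|\tilde Z||n-\tilde n|^2dy,\\
a(z)^2=\iint_{B_1(z)\times B_1(z)}|n-\tilde n|^2dm\le\int_{B_1(z)}\B.
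\end{gather*}
Suppose that $u$ is stable, and that $\eta$ is bounded with $|Z|\eta\in L^1$. Take
$\psi=|Z|\eta$ in \eqref{dual}, and note that $\psi^2/g'(u)=\eta^2Z\cdot K*Z$. We obtain
\begin{align}\label{SZ}
\iint\bigl(2\eta\tilde\eta-n\cdot\tilde n\,(\eta^2+\tilde\eta^2)\bigr)dm\le0.
\end{align}
Equivalently, $\int\B\eta^2\le\iint(\eta-\tilde\eta)^2dm$. With a Lipschitz cutoff this
gives, for concentric balls,
\begin{align}\label{SZR}
\int_{B_R}\B\le CR^{-2}\int_{B_{2R}}|Z|.
\end{align}

\begin{lem}\label{Lclose}
Let $u$ be stable and $z\in T$. Then $\int_{B_{1/2}(z)}|Z|\ge c$. If $a(z)=0$, then $u$ is
a layer. For every $M$ there is $\varepsilon>0$ such that, if $a(z)<\varepsilon$, then $u$
is within $1/M$ of a layer in $C^2(B_M(z))$.
\end{lem}
\begin{proof}
If $a(z)=0$, then $N-1$ independent directional derivatives of $u$ vanish in $B_1(z)$, and
hence everywhere by analyticity. So $u$ is a stable solution of one variable. By
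\eqref{SZR} with $N=1$ it is monotone. Its limits are stable constants, and $0$ is
unstable. Since $z\in T$, $u$ is a layer.

The other claims follow by compactness. Indeed, stable solutions with $0\in T$ form a
compact set in $C^2_{\rm loc}$, and none of them is constant on a ball. On this set $a(0)$
is continuous, because
$|n-\tilde n|^2|Z||\tilde Z|=2(|Z||\tilde Z|-Z\cdot\tilde Z)$.
\end{proof}

Given such $M$ and $\varepsilon$, we call $z\in T$ \emph{good} if $a(z)<\varepsilon$, and
\emph{bad} otherwise. The bad points in $B_R$ are covered by
$C\varepsilon^{-2}\int_{B_{R+1}}\B$ unit balls. Finally, fix a smooth odd nondecreasing
function $\theta$ with $\theta'(0)>0$ and $\theta=1$ on $[1-\delta_0,\infty)$. The field
$Y=\nabla(\theta(u))=|Y|n$ is supported in $T$, and $|Y|\le C|Z|$.

\section{Proof of Theorem \ref{T2}}
We may take $N=3$. Suppose that $u$ is stable, $|u|<1$, and $u$ is not a layer. Fix
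$p_0\in T$, so that $a(p_0)>0$. We use parameters
\begin{align*}
H\ll\ell\ll M\ll\varepsilon^{-1}\ll M_1\ll L,\qquad\Lambda=(\log L)^{3/2},
\end{align*}
each chosen large in terms of the preceding ones. In particular Lemma \ref{Lclose}
applies, and we arrange that $p_0$ is bad. Constants depend only on $\beta$ unless a
subscript says otherwise. Cubes are those of the unit lattice.

In $\R^3$, $K$ is a multiple of the average of $e^{-s|x|}$ over $s\in[k,k_1]$. Hence, as a
function of the radius,
\begin{align}\label{K3}
ce^{-5kt/4}K(\rho)\le K(\rho+t)\le e^{-kt}K(\rho),\qquad\rho,t\ge0.
\end{align}

\subsection{The main argument}\

\texttt{Step 1}. \emph{The interface.} Let $\chi(x)=\ell^{-2}\chi_0(x/\ell)$, where
$\chi_0\in C_c^\infty(B_1)$ is radial, nonincreasing, and has integral $1$ on the plane
$\{x_3=0\}$. Put $\bar u=\chi*\theta(u)$. For the layer $U(x_3)$, this is an odd
nondecreasing function of $x_3$ with positive derivative at $0$. So if $z$ is good, the
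zeros of $\bar u$ in $B_{M/2}(z)$ form a single graph, which lies in $T$ and is
$C^2$-close to a plane.

Let $\Sigma$ be the set of zeros of $\bar u$ at distance less than $5$ from a good point.
It is an embedded surface, with normal $\nu=\nabla\bar u/|\nabla\bar u|$ and second
fundamental form $A$, where $|A|\le1$. Let $\Sigma_g$ be its open subset of good points.
For $p\in\Sigma_g$ we have $|n-\nu(p)|\le\frac1{100}$ on $B_H(p)$.

Let $I$ be the union of $\Sigma_g$ and the set of bad points. It is closed,
$\Sigma\subset I\subset T$, and $T$ lies within distance $C$ of $I$. Let $d=\dist(\cdot,I)$
and let $\pi:\R^3\to I$ be a Borel nearest point map. Put $Z_0=(g\circ U)'$ and
\begin{align*}
\sigma=\int_{|z|,|\tilde z|\le H}\int_{w\in\R^2,\,|w|\le H}
w_1^2K(w,z-\tilde z)Z_0(z)Z_0(\tilde z)\,dw\,dz\,d\tilde z\ge c.
\end{align*}
Let $\OO=\{(x,y):n\cdot\tilde n\le-\frac12\}$. The next lemma is proved in \S\ref{Scurv}.

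\begin{lem}\label{Lcurv}
Let $f\ge0$ on $\Sigma_g$ and $\eta\ge0$ on $\R^3$ be measurable, with $\eta\ge f(p)$ on
$B_{3\ell}(p)$ for all $p\in\Sigma_g$. Then
\begin{align*}
\sigma\int_{\Sigma_g}|A|^2f^2\le1.1\iint_{\OO^c}|n-\tilde n|^2\eta\tilde\eta\,dm.
\end{align*}
\end{lem}

\texttt{Step 2}. \emph{An isolated cluster.} For $p\in\Sigma_g$, consider the graphs
through $p$, over open discs in $T_p\Sigma$ centered at $p$, which lie in $\Sigma_g$ and
have slope less than $\frac1{100}$. Let $S(p)$ be the largest one and $t(p)\le\infty$ its
radius. For bad $p$ put $t(p)=0$.

If $0<t(p)<\infty$, the closure of $S(p)$ contains a bad point, or else a point of slope
$\frac1{100}$. In the second case we call $p$ \emph{curved}. Morrey's inequality then
gives $1\le Ct(p)^{1/5}\|A\|_{L^{5/2}(S(p))}$. Since $|A|\le1$,
\begin{align}\label{morrey}
\int_{S(p)}|A|^2\ge c\,t(p)^{-1/2}.
\end{align}

Call $p\in I$ \emph{rough} if $t(p)\le100(\Lambda+1)$. Let $\C$ be the set of points which
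can be reached from $p_0$ by a chain of rough points with steps shorter than $L$. All other
rough points have distance at least $L$ from $\C$. We claim that $\C$ is bounded.

By \eqref{SZR}, $\int_{B_R}\B\le CR$. Apply Lemma \ref{Lclose} with an arbitrary large $M'$
in place of $M$. For large $R$, it shows that $T\cap B_R$ is covered by
$C_{M'}R+CR^3/M'$ unit balls. Thus $\int_{B_R}|Z|=o(R^3)$ by Lemma \ref{Ldecay}, and
\eqref{SZR} improves to $\int_{B_R}\B=o(R)$. On the other hand, by \eqref{morrey} and Lemma
\ref{Lcurv}, $\int_{B_L(p)}\B$ has a positive lower bound over all rough $p$. An unbounded
$\C$ would meet every shell of width $L$ around $p_0$, which is incompatible with these
two bounds.

\texttt{Step 3}. \emph{Test functions.} Let $\C_0=\{p\in\C:t(p)\le100(M_1+1)\}$. We choose
finitely many \emph{seeds} in $\Sigma_g$:
\begin{itemize}
\item a maximal $1$-separated subset of $\{p\in\Sigma_g:\dist(p,\C_0)\le3M_1\}$;
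\item a maximal set of curved points of $\C$ whose mutual intrinsic distances in $\Sigma$
are at least $500(\Lambda+1)$.
\end{itemize}
For $p\in\Sigma_g$, let $r(p)\le\infty$ be the intrinsic distance in $\Sigma$ from $p$ to
the seeds. Put $r=0$ at the bad points of $\C$, and $r=\infty$ at the other bad points.
Then
\begin{align}\label{collar}
r\le2\quad\text{on }\{p\in I:\dist(p,\C_0)\le3M_1\}.
\end{align}
Also $r\le\Lambda^2$ on $S(p)$ for every curved $p\in\C$. Any rough point within distance
$L/4$ of $\{r\le L/2\}$ belongs to $\C$. Define
\begin{align*}
G=\int_{\Sigma_g\cap\{r\le\Lambda^2\}}|A|^2
+\#\{\text{cubes containing a bad point of }\C\}\in[1,\infty).
\end{align*}
Let $t\le100(\Lambda+1)$. Within distance $2t$ of any $p\in\C$ with $t(p)\le t$ there is a
bad point of $\C$, or a graph satisfying \eqref{morrey} which is counted in $G$. Taking a
maximal $5(1+t)$-separated set of such $p$, we find that
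\begin{align}\label{count}
\{p\in\C:t(p)\le t\}\text{ meets at most }C(1+t)^4G\text{ cubes.}
\end{align}
In particular $\{r\le L/2\}$ meets at most $L^4G$ cubes. The seeds of the second kind have
disjoint graphs $S(p)$. By \eqref{morrey} and \eqref{count},
\begin{align}\label{seeds}
\text{the number of seeds is at most }C_{M_1}\Lambda^{1/2}G.
\end{align}

Let $\phi$ be Lipschitz and nonincreasing, with $\phi=1$ on $[0,L^{1/4}]$ and $\phi=0$ on
$[L/2,\infty]$. Set
\begin{gather*}
\eta=\phi\circ r\circ\pi,\qquad
\lambda(p)=\operatorname{ess\,sup}\{|\phi'(s)|:|s-r(p)|\le3\Lambda\},\\
X=\iint\bigl(1-\tfrac121_{\OO}\bigr)|n-\tilde n|^2\eta\tilde\eta\,dm,
\end{gather*}
with $\lambda=0$ where $r=\infty$. By Lemma \ref{Ldecay}, $|Z|\eta\in L^1$.

For $p\in\Sigma_g$ we have $\eta\ge\phi(r(p)+M)$ on $B_{3\ell}(p)$. To see this, assume
$r(p)\le L/2$. If a bad point lies in $B_M(p)$, use \eqref{collar}. Otherwise
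$I\cap B_{M/2}(p)$ is a nearly flat graph in $\Sigma_g$, and it contains
$\pi(B_{3\ell}(p))$. Also, $\eta=1$ on the unit ball around any bad point of $\C$. Lemma
\ref{Lcurv} and the definition of bad points now give
\begin{align}\label{gain}
\sigma\int_{\Sigma_g}|A|^2\phi(r+M)^2\le1.1X,\qquad G\le C\varepsilon^{-2}X.
\end{align}
Stability yields an upper bound for $X$, proved in \S\ref{Ssheet}.

\begin{lem}\label{Lsheet}
$X\le2.2\,\sigma\int_{\Sigma_g}\lambda^2+Ce^{-kM_1/2}G$.
\end{lem}

\texttt{Step 4}. \emph{Area growth.} Let $V(R)$ be the area of $\Sigma_g\cap\{r\le R\}$,
where $L^{1/2}\le R\le L/3$, and let $p$ be a point of this set. By \eqref{collar}, a path
from $p$ to the seeds of length less than $r(p)+1$ can come within distance $1$ of a bad
point only in its last three units of length. Such paths stay in a compact subset of
$\Sigma$. So a minimizing geodesic exists, and its points at length more than $2$ from the
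seed are good.

Use geodesic polar coordinates $(s,\omega)$ at each seed, with Jacobian $j(s)$. Let $s_*$
be the supremum of the $s\le R$ for which the ray reaches a good point with $r=s$. The rays
$0\le s\le s_*$ cover $\Sigma_g\cap\{r\le R\}$. Their interiors are disjoint, and $j>0$
there. The Gauss curvature is at least $-\frac12|A|^2$. Hence $j''\le\frac12|A|^2j$, with
$j(0)=0$ and $j'(0)=1$, and therefore
\begin{align*}
\int_0^{s_*}j\,ds\le\frac{R^2}2+\frac14\int_0^{s_*}|A|^2(R-s)^2j\,ds.
\end{align*}
We integrate in $\omega$, sum over the seeds, and use $j\le C$ for $s\le2$. By
\eqref{seeds},
\begin{align*}
V(R)\le C_{M_1}\Lambda^{1/2}GR^2+\frac14\int_{\Sigma_g}|A|^2(R-r)_+^2.
\end{align*}
Choose $\phi(s)=\min\{1,(R+M-s)_+/(R+M-L^{1/4})\}$. Then $(R-r)_+\le R\phi(r+M)$. Moreover
$\lambda\le1.01/R$, and $\lambda=0$ where $r>R+4\Lambda$. Since
$\frac14\cdot1.1\cdot2.2\cdot1.01^2<\frac23$, \eqref{gain} and Lemma \ref{Lsheet} give
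\begin{align*}
V(R)\le C_{M_1}\Lambda^{1/2}GR^2+\tfrac23V(R+4\Lambda).
\end{align*}
Iterate this $\lceil\Lambda\rceil$ times. As $V(L/2)\le CL^4G$ and
$(2/3)^\Lambda L^4\le1$, we get
\begin{align}\label{area}
V(R)\le C_{M_1}\Lambda^{1/2}GR^2,\qquad L^{1/2}\le R\le L/4.
\end{align}

\texttt{Step 5}. \emph{Conclusion.} Now let $\phi(s)=4\log(L^{3/4}/s)/\log L$ on
$[L^{1/2},L^{3/4}]$, extended by $1$ and $0$. Summing \eqref{area} dyadically gives
$\int\lambda^2\le C_{M_1}\Lambda^{1/2}G/\log L$. By \eqref{gain} and Lemma \ref{Lsheet},
\begin{align*}
G\le C\varepsilon^{-2}\bigl(C_{M_1}(\log L)^{-1/4}+e^{-kM_1/2}\bigr)G.
\end{align*}
This is false when $M_1$, and then $L$, are large. It remains to prove the two lemmas.

\subsection{Proof of Lemma \ref{Lcurv}}\label{Scurv}
Fix $p\in\Sigma_g$, and take coordinates $x=(\hat x,x_3)$ with $p=0$ and $\nu(p)=e_3$. Let
\begin{align*}
D=\{|\hat x|<2\ell,\ |x_3|<H\},\qquad
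P_p=\{(x,y)\in D\times D:|\hat x-\hat y|\le H\},
\end{align*}
and let $dm_0=K(x-y)Z_0(x_3)Z_0(y_3)dxdy$. Since $M$ is large, $P_p\subset\OO^c$ and
$m_0\le1.01m$ on $P_p$. Also $Y=0$ on $B_\ell\setminus D$, and
$\bigl||Y|-(\theta\circ U)'(x_3)\bigr|\le1/\ell$ on $D$.

Fix $j\in\{1,2\}$, and put $v=n_j$ and $E=\iint_{P_p}(v-\tilde v)^2dm_0$. The density of
$m_0$ is at least $c_H$ on $P_p$. Comparing $v$ with its averages over columns of radius
$H$, we find a function $\bar v(\hat x)$ with $\|v-\bar v\|_{L^2(D)}\le C_HE^{1/2}$. By
chaining, $v$ is within $C_H\ell E^{1/2}$ of a constant in $L^2(D)$. Since
$\int\chi|Y|v=\partial_j\bar u(0)=0$, it follows that $\|v\|_{L^2(D)}\le C_H\ell E^{1/2}$.

Write $\simeq$ for equality up to an error $C_H\ell^{-2}E^{1/2}$. The two bounds above have
the following consequences.
\begin{itemize}
\item If $|h|\le C_H\ell^{-4}$, then $\int_Dhv\simeq0$.
\item For $i=1,2$, the number $\Gamma_i=\int_D\partial_i\chi(\hat x,0)w(x_3)v\,dx$ is the
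same, up to $\simeq$, for all weights $w$ with $|w|\le C_H$ and $\int_{-H}^Hw=1$.
\end{itemize}
We have $\partial_i\partial_j\bar u(0)=-\int\partial_i\chi\,|Y|v$ and
$|\nabla\bar u(0)|=2+O_H(1/\ell)$. Taking $w=\frac12(\theta\circ U)'$, we obtain
\begin{align*}
A_{ij}=\partial_i\partial_j\bar u(0)/|\nabla\bar u(0)|\simeq-\Gamma_i.
\end{align*}
Next consider
\begin{align*}
b_i=\iint_{P_p}\chi\bigl(\tfrac{x+y}2\bigr)(x_i-y_i)(v-\tilde v)\,dm_0
=2\iint_{P_p}\chi\bigl(\tfrac{x+y}2\bigr)(x_i-y_i)v\,dm_0.
\end{align*}
On $P_p$ we have
$\chi(\frac{x+y}2)=\chi(\hat x,0)-\frac12(\hat x-\hat y)\cdot\hat\nabla\chi(\hat x,0)
+O_H(\ell^{-4})$. Integrating in $y$ and using the symmetry of $K$ gives
$b_i\simeq-\sigma\Gamma_i\simeq\sigma A_{ij}$. The integral of $\chi$ over any plane is at
most $1$. So the Cauchy-Schwarz inequality gives
$b_1^2+b_2^2\le\sigma\iint_{P_p}\chi(\frac{x+y}2)(v-\tilde v)^2dm_0$. Summing over $j$,
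\begin{align*}
\sigma|A(p)|^2\le\iint_{P_p}\Bigl(1.03\,\chi\bigl(\tfrac{x+y}2-p\bigr)+C_H\ell^{-4}\Bigr)
|n-\tilde n|^2dm.
\end{align*}
Multiply by $f(p)^2\le\eta\tilde\eta$ and integrate in $p$. For fixed $(x,y)$, the points
$p$ with $(x,y)\in P_p$ lie on one nearly flat graph of area at most $C\ell^2$. The total
weight is thus at most $1.05+C_H\ell^{-2}\le1.1$. \qed

\subsection{Proof of Lemma \ref{Lsheet}}\label{Ssheet}
The integrand in \eqref{SZ} equals
$|n-\tilde n|^2\eta\tilde\eta-n\cdot\tilde n\,(\eta-\tilde\eta)^2$. On $\OO$ it is at least
$|n-\tilde n|^2\eta\tilde\eta$, and also at least $\frac12(\eta^2+\tilde\eta^2)$. Hence
\begin{align}\label{start}
X+\frac12\iint_{\OO}\eta^2dm\le\iint_{\OO^c}(\eta-\tilde\eta)^2dm.
\end{align}
Write $p=\pi(x)$, $q=\pi(y)$ and $\rho=|p-q|$. Only pairs with $\min\{r(p),r(q)\}\le L/2$
contribute on the right. For cubes $Q,Q'$, let $K_{QQ'}$ be the value of $K$ at the
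distance between their centers. By Lemma \ref{Ldecay} and \eqref{K3},
$dm\le CK(\rho)e^{-k(d+\tilde d)/4}dxdy$. Therefore, for $s\ge0$,
\begin{align}\label{cube}
m\{p\in Q,\ q\in Q',\ d+\tilde d\ge s\}\le Ce^{-ks/8}K_{QQ'}.
\end{align}
We divide the pairs into four classes, each symmetric in $x$ and $y$.

\texttt{Case 1}: $\rho\ge\Lambda$. By \eqref{cube}, the contribution is at most
$CL^4Ge^{-k\Lambda/2}\le e^{-kM_1/2}G$.

\texttt{Case 2}: $\rho<\Lambda$, and some $z\in I$ within distance $M$ of the segment
$[p,q]$ has $t(z)\le100(\rho+1)$. Then $z\in\C$. If $\rho\le M_1$, then $z\in\C_0$, and
$\eta=\tilde\eta=1$ by \eqref{collar}. By \eqref{count} and \eqref{cube}, the other pairs
contribute at most
\begin{align*}
C\sum_{j\ge M_1-1}j^{10}e^{-kj}G\le Ce^{-kM_1/2}G.
\end{align*}

For the remaining pairs, no bad point lies within distance $M$ of $[p,q]$. Any zero of
$\bar u$ is within distance $\ell$ of $T$. Hence every zero $z\in[p,q]$ belongs to
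$\Sigma_g$, and $t(z)>100(\rho+1)$. In each cube $Q$ which contains the point $p$ of such a
pair, fix one such point $p_Q$. Let $\lambda_Q$ be the infimum of $\lambda$ on
$\Sigma\cap B_1(p_Q)$. Then $\sum_Q\lambda_Q^2\le C\int_{\Sigma_g}\lambda^2$.

\texttt{Case 3}: the intrinsic distance from $p$ to $q$ is at most $1.01\rho$. Then
$|\eta-\tilde\eta|\le1.01\rho\min\{\lambda(p),\lambda_Q\}$, where $p\in Q$. When
$d,\tilde d,\rho\le H$, use the normal coordinates $x=p+z\nu(p)$ and
$y=q+\tilde z\nu(q)$. For an exact layer, the integral of $\rho^2dm$ over these pairs is
$2\sigma$ per unit area in $p$. Since $M$ is large, they contribute at most
$2.1\sigma\int\lambda^2$. By \eqref{cube}, the other pairs contribute at most
$Ce^{-kH/8}\sum_Q\lambda_Q^2$.

\texttt{Case 4}: all other pairs. Let $z\in[p,q]$ be a zero of $\bar u$. The angle between
$T_z\Sigma$ and $T_p\Sigma$ has sine less than $\frac15$. Otherwise, over a suitable
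segment of length $40\rho$ centered at $z$, the graph $S(z)$ would pass from below $S(p)$
to above it. At a common point, the tangent plane of $\Sigma$ would make an angle of at most
$\frac1{100}$ with both planes, which is impossible.

Thus $|\nu(z)\cdot\nu(p)|>0.97$, and $S(z)$ contains a graph $S_z\ni z$ over the disc of
radius $2\rho$ in $T_p\Sigma$ centered at $p$. Any two of these graphs are equal or
disjoint, and $S_q\ne S_p$. We claim:
\begin{align}\label{between}
\begin{gathered}
\text{if }\nu(q)\cdot\nu(p)>0,\text{ there is }q'\in[p,q]\cap\Sigma_g\\
\text{with }\nu(q')\cdot\nu(p)<-0.97\text{ and }|q-q'|\ge M/2.
\end{gathered}
\end{align}
Let $\nu(p)$ point upwards, and suppose that $q$ lies above $S_p$; the other case is
symmetric. After its last point on $S_p$, the segment stays above $S_p$, and at first
$\bar u>0$. Let $q'$ be the next zero of $\bar u$. The segment reaches $S_{q'}$ from below,
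through points where $\bar u>0$. So $\nu(q')$ points downwards. As $q$ is good and $\nu(q)$
points upwards, $|q-q'|\ge M/2$. This proves \eqref{between}.

Let $W_Q=\sum K_{QQ'}$, summed over the cubes $Q'$ which contain a point $q'\in\Sigma_g$
with $\nu(q')\cdot\nu(p_Q)\le-0.9$. Note that $W_Q\le C$. Consider the pairs of Case 4 in
$\OO^c$ with $p\in Q$.
\begin{itemize}
\item If $\nu(q)\cdot\nu(p)<0$, then $d+\tilde d\ge H$, since otherwise $(x,y)\in\OO$. By
\eqref{cube}, these pairs have measure at most $Ce^{-kH/8}W_Q$.
\item If $\nu(q)\cdot\nu(p)>0$, then $K(p-q)\le e^{-k|q-q'|}K(p-q')$, with $q'$ as in
\eqref{between}. Sum \eqref{cube} first over the cube of $q$ and then over that of $q'$.
These pairs have measure at most $Ce^{-kM/4}W_Q$.
\end{itemize}
Let $\eta_Q$ be the supremum of $\phi\circ r$ on $I\cap Q$. Since
$(\eta-\tilde\eta)^2\le\eta^2+\tilde\eta^2$, Case 4 contributes at most
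$Ce^{-kH/8}\sum_Q\eta_Q^2W_Q$.

For $q'$ as in the definition of $W_Q$, the set $B_1(p_Q)\times B_1(q')$ lies in $\OO$ and
has measure at least $cK_{QQ'}$. Taking one $q'$ in each $Q'$, we get sets with bounded
overlap. On $B_1(p_Q)$ we have $\eta_Q\le\eta+C\lambda_Q$. Hence
\begin{align*}
\sum_Q\eta_Q^2W_Q\le C\iint_{\OO}\eta^2dm+C\sum_Q\lambda_Q^2.
\end{align*}
Now add up the four cases. For large $H$, the term $Ce^{-kH/8}\iint_{\OO}\eta^2dm$ is
absorbed on the left of \eqref{start}, and
$Ce^{-kH/8}\sum_Q\lambda_Q^2\le0.1\sigma\int\lambda^2$. This proves the lemma, and with it
Theorem \ref{T2}. \qed

\section{Proof of Theorem \ref{T3}}
As shown in Section 2, $u$ is stable. By Theorem \ref{T2} we may assume $4\le N\le8$.
Constants now depend on $N$ and $\beta$. We show that $u$ is a minimizer which is flat at
large scales, and then prove a decay estimate for $\B$.

\begin{lem}\label{Lmin}
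For every ball $\Omega$ and every $\varphi\in C_c^\infty(\Omega)$,
$J(u+\varphi,\Omega)\ge J(u,\Omega)$.
\end{lem}
\begin{proof}
Let $g_*=g$ on $[-1,1]$ and $g_*(s)=\operatorname{sign}s$ elsewhere, and let $G_*$ be a
primitive of $g_*$. For $\psi\in H^2(\R^N)$ put
\begin{align*}
J_*(\psi)=\frac12\int\bigl(|\Delta\psi|^2+\beta|\nabla\psi|^2+2\psi^2\bigr)
-2\int_\Omega\bigl(G_*(u+\psi)-G_*(u)-g(u)\psi\bigr).
\end{align*}
By \eqref{eq} and the inequality $s\,g(s)\le s\,g_*(s)$, we have
$J(u+\varphi,\Omega)-J(u,\Omega)\ge J_*(\varphi)$. Since $G_*$ is Lipschitz, $J_*$ has a
minimizer $\psi$. It suffices to show that $\psi=0$.

The function $v=u+\psi$ satisfies $v=K*(1_\Omega g_*(v)+1_{\Omega^c}g(u))$. So $v$ is
continuous and $|v|<1$. Moreover, if a solution $w$ satisfies $w>u$ in $\R^N$ and $w\ge v$
on $\bar\Omega$, then $w>v$ on $\bar\Omega$, by \eqref{conv} and the monotonicity of $g_*$.

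If $u^+$ is a layer, its upward translates tend to $1$. Sliding them back shows that
$u^+>v$ on $\bar\Omega$. This also holds if $u^+=1$. Hence $u(\cdot+te_N)>v$ on
$\bar\Omega$ for large $t$, and sliding $t$ down to $0$ gives $u\ge v$ there. Likewise
$u\le v$ on $\bar\Omega$. The equation for $v$ then gives $v=u$.
\end{proof}

\begin{lem}\label{Lflat}
For $R\ge1$, the part of $T$ in any ball of radius $R$ is covered by $CR^{N-1}$ unit balls.
Let $x_j\in T$, $R_j\to\infty$ and $x=x_j+R_j\xi$. Along a subsequence there is a unit
vector $e$ with the following properties.
\begin{itemize}
\item[(i)] $u\to\operatorname{sign}(e\cdot\xi)$ locally uniformly in $\{e\cdot\xi\ne0\}$.
\item[(ii)] For $h=|Z|$ and $h=\beta|\nabla u|^2+2|D^2u|^2$, the measures $R_jh\,d\xi$
converge to $\bar h\,\mathcal H^{N-1}|_{e^\perp}$. Here $\bar h>0$ is the integral over $\R$
of the same expression for $U$.
\item[(iii)] The measures $R_j|n-e|^2|Z|\,d\xi$ converge to $0$.
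\end{itemize}
\end{lem}
\begin{proof}
\texttt{Step 1}. We first prove density estimates, following \cite{CC}. Let
$V(r)=\int_{B_r}(1+u)^2$ and $\Delta_r=V(r+1)-V(r)$. Let $\zeta$ be a cutoff of $B_r$ in
$B_{r+1}$. Comparing $u$ with $u-\zeta(1+u)$ and using Lemma \ref{Ldecay}, we get
\begin{align*}
J(u,B_{r+1})\le C\Delta_r\le Cr^{N-1},\qquad r\ge1.
\end{align*}
This gives the covering bound. By Lemma \ref{Ldecay} and \eqref{SZR}, it follows that
$\int_{B_R}(1-u^2)\le CR^{N-1}$ and $\int_{B_R}\B\le CR^{N-3}$.

The Sobolev inequality for $\zeta(1+\theta(u))$ gives
$|B_r\cap\{u\ge0\}|^{(N-1)/N}\le C\Delta_r$. On $\{u<0\}$ we have $(1+u)^2\le(1-u^2)^2$.
Hence $V(r)\le C(\Delta_r+\Delta_r^{N/(N-1)})$. If the center is in $T$, then $V(1)\ge c$,
and so $V(r)\ge cr^N$ for $r\ge1$. The same holds for $\int_{B_r}(1-u)^2$.

\texttt{Step 2}. Let $h$ be one of the functions in (ii), or the density of $J$. Put
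$h_0=h-\frac12\bar h|Z|$. For the profile $U$, the integral of $h_0$ over $\R$ is zero. We
claim that $R_jh_0\,d\xi\rightharpoonup0$.

We may replace $h_0$ by its mollification at a fixed large scale $\ell$. For a layer, this
mollification is $O(\ell^{-2})$. If $M\gg\ell$ in Lemma \ref{Lclose}, the same bound holds
within distance $2\ell$ of the good points. The part of this neighborhood in $B_R$ has
volume at most $C\ell R^{N-1}$, because a ball of radius $\ell$ around a good point has
energy at least $c\ell^{N-1}$. The $2\ell$-neighborhood of the bad points has volume at
most $C_{\ell,\varepsilon}R^{N-3}$ in $B_R$. The rest of $B_R$ contributes at most
$Ce^{-c\ell}R^{N-1}$, by Lemma \ref{Ldecay}. Letting $R\to\infty$ and then $\ell\to\infty$
proves the claim.

\texttt{Step 3}. By $BV$ compactness for $g(u)$, along a subsequence $u\to1_E-1_{E^c}$ in
$L^1_{\rm loc}(d\xi)$, and $R_j|Z|\,d\xi\rightharpoonup\mu\ge2|D1_E|$. By Step 2, the
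rescaled energies converge to $\frac12\sigma_0\mu$, where $\sigma_0=J(U,\R)$.

We now use the usual recovery construction (cf.\ \cite{HPS}). Let $t'<t$, and let $E'$
have finite perimeter in $B_t$ and agree with $E$ outside $B_{t'}$. Approximate $E'$ in
measure and perimeter by smooth sets, and place the profile $U$ along their boundaries. A
diagonal argument gives functions $v_j$ with $|v_j|\le1$ which converge to
$1_{E'}-1_{E'^c}$ in $L^1(B_t,d\xi)$. Their energy in $B_{tR_j}(x_j)$ is at most
$(\sigma_0|D1_{E'}|(B_t)+o(1))R_j^{N-1}$.

On some shell of unit width between the radii $t'R_j$ and $tR_j$, both energies and
$\int|u-v_j|^2$ are $o(R_j^{N-1})$. Join $v_j$ to $u$ by a cutoff on that shell, apply
Lemma \ref{Lmin}, and let $t'\to t$. This gives $\mu(B_t)\le2|D1_{E'}|(B_t)$. So $E$
minimizes perimeter, and $\mu=2|D1_E|$.

By Step 1, $0\in\partial E$. Also $\partial_N1_E\ge0$. It is classical that a perimeter
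minimizer in $\R^N$, $N\le8$, with nonempty boundary and $\partial_N1_E\ge0$ is a half
space (see \cite[Chapter 17]{Gi} and \cite{Sa}). Let $e$ be its inner normal. The density
estimates show that the rescaled sets $T$ accumulate only on $\partial E$. With Lemma
\ref{Ldecay} this gives (i), and Step 2 gives (ii). Finally
$|n-e|^2|Z|=2(|Z|-Z\cdot e)$, and $R_jZ\cdot e\,d\xi\rightharpoonup2|D1_E|=\mu$. This gives
(iii).
\end{proof}

\begin{lem}\label{LCP}
For balls centered at a point $x_0\in T$, large $r$, and all unit vectors $e$,
\begin{align}
r^2\int_{B_r}\B&\le C\int_{B_{3r}}|n-e|^2|Z|+Ce^{-cr},\label{cacc}\\
\min_{|e'|=1}\int_{B_r}|n-e'|^2|Z|&\le Cr^2\int_{B_{10r}}\B+Ce^{-cr}.\label{poin}
\end{align}
\end{lem}
\begin{proof}
\texttt{Step 1}. Let $\Psi=|Z|-Z\cdot e=\frac12|n-e|^2|Z|$ and $b=K*|Z|-|\nabla u|\ge0$.
By \eqref{jac}, $\B=2b|Z|$ and $\Psi/g'(u)=K*\Psi-b$. Let $\eta$ be a Lipschitz cutoff of
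$B_r$ in $B_{2r}$. From \eqref{dual} with $\psi=\Psi\eta$, and from \eqref{jac}, we get
respectively
\begin{align*}
\int b\Psi\eta^2\le\frac12\iint|n-e|^2(\eta-\tilde\eta)^2dm,\qquad
\int b\,(Z\cdot e)\eta^2=\frac12\iint(\eta^2-\tilde\eta^2)(n-\tilde n)\cdot e\,dm.
\end{align*}
Add these, and use $|(n-\tilde n)\cdot e|\le\frac12|n-\tilde n|(|n-e|+|\tilde n-e|)$.
Young's inequality gives $\int\B\eta^2\le C\iint|n-e|^2(\eta-\tilde\eta)^2dm$, and
\eqref{cacc} follows.

\texttt{Step 2}. We have $\Psi\le g'(u)K*\Psi$, and $g'(u)\le3\delta_0$ off $T$. So
$\Psi\le\mathcal S*(1_T\Psi)$ by \eqref{neu}. It therefore suffices to prove \eqref{poin}
with $T\cap B_{2r}$ as the domain on the left.

Take $0\le\kappa\in C_c^\infty(B_1)$ with $\kappa=1$ on $B_{1/2}$. Put
$\Phi=(\kappa*Z)/(\kappa*|Z|)$ and $\alpha(x)^2=\int_{B_1(x)}\B$. By Lemma \ref{Lclose},
$\kappa*|Z|\ge c$ on $T$. Jensen's inequality and the local lower bound on $K$ then give,
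for $x,y\in T$ with $|x-y|\le t$,
\begin{align}\label{Phi}
|n(x)-\Phi(x)|^2|Z(x)|\le C\B(x),\qquad|\nabla\Phi(x)|\le C\alpha(x),\qquad
|\Phi(x)-\Phi(y)|\le C_t\alpha(x).
\end{align}
If $e'$ is a unit vector nearest to $v\in\R^N$, then $|n-e'|\le2|n-v|$. So it is enough to
find $v$ with
\begin{align}\label{goal}
\|\Phi-v\|_{L^2(T\cap B_{2r})}\le Cr\|\alpha\|_{L^2(B_{8r})}.
\end{align}

\texttt{Step 3}. Fix a small $\gamma>0$. Let $B$ be a ball of radius $s$ centered on $T$,
and put $\alpha_B=s^{1-N}\int_{T\cap2B}\alpha$. We claim that there is $s_0$ such that, for
$s\ge s_0$, we have $\int_B|Y|\ge cs^{N-1}$, and some vector $v_B$ satisfies
\begin{align}\label{weak}
|\Phi-v_B|\le C_\gamma s\,\alpha_B\quad\text{on }T\cap B,\text{ except on a set of
$|Y|dx$-measure }\le\gamma s^{N-1}.
\end{align}
By compactness, Lemma \ref{Lflat} provides a direction $e$ for $B$, with errors that vanish
as $s\to\infty$ uniformly in the center. Take coordinates centered at $B$ with $e=e_N$, and
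consider the cylinder $\{|\hat x|<s,\ |x_N|<s\}$. On each of its vertical segments,
$\int Y_Ndx_N=2$. Together with (i), this gives the lower bound on $\int_B|Y|$.

Call a segment \emph{regular} if $\partial_Nu>\frac12|\nabla u|$ at all its points in $T$.
It then meets $T$ in a single interval, and $2\le\int|Y|dx_N\le4$. A point of $T$ violating
this inequality is bad, or else $\int|n-e|^2|Z|\ge c$ on the unit ball around it. Such
points are covered by $o(s^{N-1})$ unit balls. Since $\int(|Y|-Y_N)=o(s^{N-1})$ on the
cylinder, the irregular segments have $|Y|dx$-measure $o(s^{N-1})$.

Let $\bar\Phi(\hat x)=\frac12\int\Phi Y_Ndx_N$. As $Y$ is a gradient, and vanishes near the
top and bottom,
\begin{align*}
\partial_i\bar\Phi=\frac12\int(Y_N\partial_i\Phi-Y_i\partial_N\Phi)\,dx_N,\qquad i<N.
\end{align*}
Thus $|\nabla\bar\Phi|\le C\int1_T\alpha\,dx_N$. On the part of a regular segment in $T$,
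$|\Phi-\bar\Phi|$ obeys the same bound. Let $v_B$ be the mean of $\bar\Phi$. By the
Poincar\'e inequality in $\R^{N-1}$, the integral of $|\Phi-v_B||Y|$ over the regular
segments is at most $Cs^N\alpha_B$. Chebyshev's inequality gives \eqref{weak}.

\texttt{Step 4}. For $y\in T\cap B_{2r}(x_0)$, consider the nested balls
$B^0=B_{4r}(x_0)$ and $B^j=B_{2^{1-j}r}(y)$, $j\ge1$. Denote their radii by $r_j$, and stop
when $r_j\in[s_0,2s_0)$. If $\gamma$ is small, each ball contains a point of $T$ at which
\eqref{weak} holds both for it and for its predecessor. Telescoping, and using \eqref{Phi}
in the last ball, we get
\begin{align*}
|\Phi(y)-v_{B^0}|\le C\alpha(y)+C\sum_jr_j\alpha_{B^j}.
\end{align*}
By the covering bound of Lemma \ref{Lflat} and the Schur test, each $\alpha_{B^j}$, as a
function of $y$, has norm at most $C\|\alpha\|_{L^2(B_{8r})}$ in $L^2(T\cap B_{2r})$. Since
$\sum r_j\le6r$, \eqref{goal} follows.
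\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mathcal D(R)=R^{3-N}\sup_{x\in\R^N}\int_{B_R(x)}\B$. Balls with $\dist(x,T)\ge2R$
contribute $O(e^{-cR})$. So $\mathcal D(R)\to0$ as $R\to\infty$, by \eqref{cacc} and Lemma
\ref{Lflat}. We claim that for some $\vartheta\in(0,1)$ and all large $R$,
\begin{align}\label{decay}
\mathcal D(\vartheta R)\le\tfrac12\bigl(\mathcal D(R)+R^{-N}\bigr).
\end{align}
Iterating \eqref{decay} gives $\mathcal D(R)\le CR^{-N}$ for large $R$, that is,
$\int_{B_R}\B\le CR^{-3}$. Then $\B=0$ almost everywhere, and $u$ is a layer by Lemma
\ref{Lclose}.

Suppose that \eqref{decay} fails for a fixed small $\vartheta$ along $R=R_j\to\infty$. Put
$\delta^2=\mathcal D(R)+R^{-N}$. Then $\delta\to0$, and all errors of size $e^{-cR}$ are
$o(\delta^2)$. There are points $x_j\in T$ with
\begin{align}\label{fail}
(\vartheta R)^{3-N}\int_{B_{3\vartheta R}(x_j)}\B\ge\tfrac12\delta^2.
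\end{align}
Translate $x_j$ to $0$. By \eqref{poin} and a covering, after a rotation we have
$\int_{B_{2R}}|n-e_N|^2|Z|\le C\delta^2R^{N-1}$. The limit direction in Lemma \ref{Lflat}
is then $e_N$.

In the variable $\xi=x/R$, put $f_j=(n-e_N)/\delta$ and $\mu_j=R|Z|\,d\xi$. Along a
subsequence, $\mu_j\rightharpoonup\mu=2\mathcal H^{N-1}|_{\{\xi_N=0\}}$ and
$f_j\mu_j\rightharpoonup f\mu$ in $B_2$, with $\|f\|_{L^2}\le C$. We have $f\cdot e_N=0$,
because $|f_j\cdot e_N|=\frac\delta2|f_j|^2$.

The convergence is strong in the unit cylinder. To see this, divide the cylinder into
vertical columns over cubes of side $\tau$. Up to exponentially small mass, each column
lies in a ball of radius $C\tau$ centered on the rescaled set $T$. Apply \eqref{poin} in
these balls and sum. It follows that $f_j$ is within $C\tau+o(1)$, in $L^2(\mu_j)$, of a
function which is constant on each column. Letting $j\to\infty$ and then $\tau\to0$, we
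obtain
\begin{align}\label{strong}
|f_j-v|^2\mu_j\rightharpoonup|f-v|^2\mu\quad(v\in\R^N),\qquad
f_j\omega_j\mu_j\rightharpoonup c_0f\mu.
\end{align}
The second limit holds for any uniformly bounded $\omega_j$ with
$\omega_j\mu_j\rightharpoonup c_0\mu$, where $c_0$ is a constant.

Since $Z$ is a gradient, $f$ is curl free in the unit disc of $\R^{N-1}$. We show that it
is also divergence free. Multiply \eqref{eq} by $\zeta\partial_Nu$, where
$\zeta=\zeta_0(\hat x/R)\zeta_1(x_N/R)$ is smooth, the $\zeta_i$ are supported in the unit
balls, and $\zeta_1=1$ near $0$. All terms containing a derivative of $\zeta_1$ are
exponentially small. Writing $u_i=\partial_iu$ and integrating by parts, we obtain
\begin{align*}
\sum_{i<N}\int u_i(\beta u_N-2\Delta u_N)\partial_i\zeta
=\sum_{i<N}\int u_i\,\partial_i(u_N\hat\Delta\zeta)+O(e^{-cR})=O(\delta R^{N-3}).
\end{align*}
The last step uses Lemma \ref{Ldecay} and $|u_i|(1-u^2)\le|n-e_N||Z|$.

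Put $\omega_j=(\beta u_N-2\Delta u_N)/g'(u)$, which is bounded by Lemma \ref{Ldecay}. The
left side above equals
$\delta R^{N-2}\int\omega_j\zeta_1f_j\cdot\nabla\zeta_0\,d\mu_j$. Moreover
\begin{align*}
\omega_j|Z|=\beta|\nabla u|^2+2|D^2u|^2-\Delta|\nabla u|^2+O(|n-e_N||Z|).
\end{align*}
By Lemma \ref{Lflat}, $\omega_j\mu_j\rightharpoonup c_0\mu$ with $c_0>0$. So \eqref{strong}
gives $\int f\cdot\nabla\zeta_0\,d\mu=0$.

Thus $f$ is harmonic, and $|f(\xi)-f(0)|\le C|\xi|$ for $|\xi|\le\frac12$. Let $e$ be the
unit vector in the direction of $e_N+\delta f(0)$, so that
$e=e_N+\delta f(0)+O(\delta^2)$. By \eqref{cacc} and \eqref{strong},
\begin{align*}
(\vartheta R)^{3-N}\int_{B_{3\vartheta R}}\B
\le C(\vartheta R)^{1-N}\int_{B_{9\vartheta R}}|n-e|^2|Z|+o(\delta^2)
\le\bigl(C\vartheta^2+o(1)\bigr)\delta^2.
\end{align*}
Here $C$ does not depend on $\vartheta$. For small $\vartheta$ this contradicts
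\eqref{fail}, and \eqref{decay} is proved.
\end{proof}

\end{document}
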